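\documentclass[a4paper,english]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\supp}{\operatorname{supp}}

\title{Below $2^n$ in the Tutte plane: forests and the three- and four-state Potts models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bj\"orklund, Husfeldt, Kaski, and Koivisto~\cite{BHKK08} showed in 2008 that the Tutte polynomial of an $n$-vertex graph can be computed in time $O^*(2^n)$. We improve the base of this bound on three curves of the Tutte plane. Our algorithms are deterministic and unconditional, and they work for all graphs.

The first curve is the line $y=1$, the last case in the \#ETH dichotomy of Brand, Dell, and Roth~\cite{BDR16}. We count the forests of each size in time $O^*(1.9^n)$.

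The other two are the hyperbolas of the Potts models with three and four states, whose partition functions we compute in time $O^*(1.999997^n)$. In particular, Max-$3$-Cut and Max-$4$-Cut can be solved, and nowhere-zero $3$-flows and $4$-flows can be counted, exponentially faster than $2^n$. The main step replaces colorings by assignments in which most vertices of a small block receive an even number of colors. With four colors, such assignments have a factorization that ordinary colorings lack.

Whether the entire Tutte polynomial can be computed faster than $2^n$ remains open.
\end{abstract}

\section{Introduction}

Many \#P-hard problems on $n$-vertex graphs can be solved in time $O^*(2^n)$ by inclusion--exclusion over vertex subsets. The Tutte polynomial is a prominent example~\cite{BHKK08}. It is natural to ask how far such bounds are from optimal.

Until recently, the counting exponential time hypothesis (\#ETH) gave a partial answer. A line of work~\cite{DHMTW14,Cur15} completed by Brand, Dell, and Roth~\cite{BDR16} showed that, under \#ETH, no hard evaluation of the Tutte polynomial has a $2^{o(n)}$-time algorithm, even on sparse graphs. In October 2026, preprints by OpenAI and Anthropic refuted the hypothesis; see Gaspers~\cite{Gas26} for a short proof and references. The Tutte polynomial of a graph with $m$ edges and no isolated vertices can now be computed in time $2^{o(m)}$~\cite{CAS26}. This bound is of no help on dense graphs, and there the question is whether the base~$2$ can be lowered.

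For some other counting problems, it can. Curticapean~\cite{Cur26} computed $n\times n$ permanents with $O^*((2-\epsilon)^n)$ operations, and Yao, Wang, and Liu~\cite{YWL26} reached the base $1.9845$. Fan and Kang~\cite{FK26} obtained exponential savings for counting Hamiltonian cycles and perfect matchings.

We obtain exponential savings for 1) counting forests, and 2) the Potts model with three or four states. Our proofs do not use the recent algorithms just mentioned.

\subsection{The Tutte polynomial on the line \texorpdfstring{$y=1$}{y=1}}

For a multigraph $G=(V,E)$ with $n$ vertices and a set $A\subseteq E$, let $k(A)$ count the components of $(V,A)$. The Tutte polynomial is
\begin{equation}\label{eq:tutte}
 T(G;x,y)=\sum_{A\subseteq E}(x-1)^{k(A)-k(E)}(y-1)^{k(A)+|A|-n}\,.
\end{equation}
By the dichotomy of Jaeger, Vertigan, and Welsh~\cite{JVW90}, evaluating it at a fixed rational point is \#P-hard, except on the hyperbola $(x-1)(y-1)=1$ and at four further points. For $y=1$, the sum ranges over the \emph{forests} of $G$, that is, over its acyclic edge sets. We are not aware of an earlier algorithm that counts the forests of an arbitrary graph in time $O^*((2-\epsilon)^n)$.

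\medskip\noindent\textbf{Our contributions:}
We give such an algorithm, and a faster one for graphs with a small vertex cover.

\begin{theorem}[Forest counting below $2^n$]\label{thm:forests}
Given an $n$-vertex multigraph, the numbers of its forests with $0,1,\dots,n-1$ edges can be computed deterministically in time $O^*(1.9^n)$. If a vertex cover of size $\tau$ is also given, they can be computed in time $O^*(2^\tau)$ and polynomial space.
\end{theorem}

For bipartite graphs, the second bound is $O^*(2^{n/2})$. The apex construction of~\cite{BDR16} reduces the permanent of a $k\times k$ zero-one matrix to counting weighted forests in a graph with a vertex cover of size $k+1$. Thus the second bound, which we prove for weighted graphs, generalizes Ryser's $O^*(2^k)$ bound for such permanents.

The proof starts from an identity that goes back to Liu and Chow~\cite{LC81}, which expresses the number of forests as a sum of determinants indexed by matchings; see also~\cite{CJSSS04}. Tabulating these determinants costs $2^n$ for matchings with $n/4$ edges. We avoid the table by writing the contribution of all $r$-edge matchings as the average of one easily evaluated polynomial of degree $2r$. The average is determined by $\binom{n}{\le r}$ values, as in Lee's decomposition of elementary symmetric polynomials~\cite{Lee16}, which Pratt~\cite{Pra19} used for counting problems. For $r>n/3$, we switch to Koivisto's ordered dynamic programming~\cite{Koi09}.

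\subsection{The Potts model with three and four states}

A \emph{$q$-coloring} of $G$ is any map $\sigma\colon V\to\{1,\dots,q\}$. Let $\operatorname{mono}(\sigma)$ be the number of edges whose ends have the same color. The partition function of the $q$-state Potts model is
\[
 Z_q(G;y)=\sum_{\sigma}y^{\operatorname{mono}(\sigma)}\,.
\]
Up to a simple factor, it equals the Tutte polynomial on the hyperbola $(x-1)(y-1)=q$. Its lowest nonzero term gives the size and the number of the maximum $q$-cuts.

For $q=2$, Williams~\cite{Wil05} computes $Z_q$ in time $2^{\omega n/3+o(n)}$, where $\omega$ is the exponent of matrix multiplication. For general $q$, his method gives $q^{\omega n/3}$, which exceeds $2^n$ for $q\ge3$ even if $\omega=2$. The value at $y=0$ counts proper colorings. It is a special case with much faster algorithms, and for fixed $q$ it is now computable in subexponential time~\cite{Gas26}. Those algorithms rely on the constraints being hard. For all of $Z_3$ or $Z_4$, and for Max-$3$-Cut and Max-$4$-Cut, the best bound we know of is $O^*(2^n)$, obtained by subset convolution~\cite{BHKK07,BHKK08}.

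One route below $2^n$ would be a faster algorithm for partitioning a set into three parts with arbitrary weights. This route was taken for the chromatic number by Bj\"orklund et al.~\cite{BCHKP25}, conditionally on the asymptotic rank conjecture.

\medskip\noindent\textbf{Our contributions:}
We obtain an unconditional improvement. It uses the fact that the weight of a color class is the exponential of a quadratic form.

\begin{theorem}[The Potts model below $2^n$]\label{thm:potts}
Given an $n$-vertex multigraph $G$, all coefficients of $Z_3(G;y)$ and $Z_4(G;y)$ can be computed deterministically in time $O^*(1.999997^n)$.
\end{theorem}

The constant is small and has not been optimized. Together, the two theorems give the following.

\begin{corollary}[The Tutte plane below $2^n$]\label{cor:tutte}
Let $(x,y)\in\Q^2$ satisfy
\[
 y=1\qquad\text{or}\qquad (x-1)(y-1)\in\{1,2,3,4\}\,.
\]
Then $T(G;x,y)$ can be computed in time $O^*(1.999997^n)$. For $q\in\{3,4\}$, the same time suffices to count the nowhere-zero $\Z_q$-flows of $G$ and to compute the size and the number of its maximum $q$-cuts.
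\end{corollary}

This falls short of a faster algorithm for the whole plane. We obtain no improvement for five or more states, for other values of $(x-1)(y-1)$, or on the rest of the line $x=1$.

To prove Theorem~\ref{thm:potts}, we fix a block $B$ of $n/12$ vertices and allow its vertices to receive \emph{sets} of colors. We express the ordinary colorings through fewer than $2^{|B|}$ terms of two kinds. Terms of the first kind come from inclusion--exclusion with an unbalanced choice of signs, and there are few of them. In terms of the second kind, almost every vertex of $B$ has an even number of colors. We evaluate these in a different way, by writing the four-state model as three coupled Ising models. A vertex with two colors interacts with only one of the three, and at most half of the vertices of $B$ have two colors. This gives the saving.

Several ingredients have been used before. Treating one block separately and applying inclusion--exclusion to the rest appears in~\cite{Bjo16,FK26}. Our sieve over signs is that of Glynn~\cite{Gly10}. Interpolating parity on a middle band is the device by which Alman and Williams~\cite{AW17} showed that Hadamard matrices are not rigid. Evaluating different pieces of a sum under different factorizations is also the principle behind the crossing lemma in the refutation of \#ETH, as presented in~\cite{Gas26}. The three Ising models are the classical Ashkin--Teller form of the four-state model, and our use of rectangular matrix multiplication for batch evaluation follows Williams~\cite{Wil14}. To our knowledge, the passage to even color sets and their factorization are new.

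\section{Preliminaries}

The notation $O^*$ hides factors polynomial in the length of the input. The edges of a multigraph are listed individually, and $m$ is their number. We assume that there are no loops, since a loop lies in no forest and multiplies $Z_q$ and $T$ by~$y$. We write $[\,\cdot\,]$ for the truth value of a statement, $[z^j]p$ for a coefficient of a polynomial $p$, and $\one_S$ for the indicator vector of a set $S$. The principal submatrix of $K$ on $S$ is $K[S]$, and the empty determinant is~$1$.

Let $H$ be the binary entropy function, so $H(1/3)=\log_2 3-2/3<0.9183$. For $0\le\alpha\le1/2$, we have
\begin{equation}\label{eq:entropy}
 \binom{n}{\le\alpha n}:=\sum_{j\le\alpha n}\binom nj\le2^{H(\alpha)n}\,.
\end{equation}
By Hoeffding's inequality, the number of subsets $X$ of a $b$-element set with $\bigl||X|-b/2\bigr|>d/2$ is at most
\begin{equation}\label{eq:hoeffding}
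 2^{b+1}\exp\bigl(-d^2/(2b)\bigr)\,.
\end{equation}

Let $U$ be a finite set, and let $g_1,g_2,\dots$ be tabulated functions with values in a commutative $\Q$-algebra. Each of the sums
\begin{equation}\label{eq:convolutions}
 \sum_{U_1\dot\cup U_2\dot\cup U_3\dot\cup U_4=U}\ \prod_{l=1}^4g_l(U_l)
 \qquad\text{and}\qquad
 \sum_{\substack{r_1,r_2,r_3\in\{\pm1\}^U\\ r_1r_2r_3=\one_U}}\ \prod_{i=1}^3g_i(r_i)
\end{equation}
can be computed with $2^{|U|}\operatorname{poly}(|U|)$ operations. The first uses fast subset convolution~\cite{BHKK07}. In the second, vectors are multiplied coordinatewise. It equals $2^{-|U|}\sum_{S\subseteq U}\prod_i\hat g_i(S)$, where $\hat g_i(S)=\sum_r g_i(r)\prod_{v\in S}r_v$ is computed by the fast Walsh--Hadamard transform.

We need two further results.

\begin{theorem}[Matrix-tree theorem, see Chaiken~\cite{Cha82}]\label{thm:mtt}
Let $L$ be the Laplacian matrix of a graph with edge weights $w_e$, and let $R\subseteq V$. Then $\det L[V\setminus R]$ is the sum of $\prod_{e\in A}w_e$ over all forests $A$ such that every component of $(V,A)$ contains exactly one vertex of $R$.
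\end{theorem}

\begin{theorem}[Coppersmith~\cite{Cop97}]\label{thm:rect}
For every fixed $\gamma>0$, the product of an $N\times\lfloor N^{0.29}\rfloor$ matrix and an $\lfloor N^{0.29}\rfloor\times N$ matrix over a commutative $\Q$-algebra can be computed with $O(N^{2+\gamma})$ operations.
\end{theorem}

The algorithm of Theorem~\ref{thm:rect} applies one fixed bilinear identity with rational coefficients recursively, to depth $O(\log N)$. Hence it lengthens numbers by only $O(\log N)$ bits beyond what a single multiplication does.

\section{Counting forests in time \texorpdfstring{$O^*(1.9^n)$}{O*(1.9\^{}n)}}

For a simple graph $G$ with edge weights $w_e$, write $w(A)=\prod_{e\in A}w_e$. Let $F(G;w)$ be the sum of $w(A)$ over all forests $A$ of $G$. This section proves the weighted form of Theorem~\ref{thm:forests}.

\begin{theorem}\label{thm:weighted}
For integer weights, $F(G;w)$ can be computed in time $O^*(1.9^n)$. Given a vertex cover of size $\tau$, it can also be computed in time $O^*(2^\tau)$ and polynomial space.
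\end{theorem}

Theorem~\ref{thm:forests} follows. Replace each class of $j$ parallel edges by one edge of weight $jz$. Then $F(G;w)$ is a polynomial in $z$ of degree less than $n$, whose coefficients are the numbers we want. We interpolate it from $n$ integer values of $z$.

\subsection{Matchings and determinants}

Let $L$ be the weighted Laplacian and put $K=I+L$. For a matching $M$, let $V(M)$ be the set of vertices it covers. For $0\le r\le n/2$, define
\[
 a_r=\sum_{\substack{M\text{ matching}\\|M|=r}}w(M)\,\det K[V\setminus V(M)]\,.
\]
We include a proof of the following known identity~\cite{LC81,CJSSS04}.

\begin{lemma}[Marking one element of each tree]\label{lem:mark}
We have $F(G;w)=\sum_r(-1)^ra_r$.
\end{lemma}

\begin{proof}
A \emph{marking} of a forest $A$ selects, in each component of $(V,A)$, either one vertex or one edge. Its sign is $-1$ to the number of selected edges. A tree has one more vertex than it has edges, so the signs of all markings of $A$ sum to $1$.

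The selected edges form a matching $M$, and the selected vertices form a set $R\subseteq V\setminus V(M)$. Every component of $(V,A\setminus M)$ contains exactly one vertex of $R\cup V(M)$. Conversely, let $A'$ be any forest with exactly one vertex of $R\cup V(M)$ in each component. The edges of $M$ join distinct components of $A'$ in disjoint pairs, so $A'\cup M$ is a forest, and $(M,R)$ is a marking of it. Theorem~\ref{thm:mtt} now gives
\[
 F(G;w)=\sum_M(-1)^{|M|}w(M)\sum_{R\subseteq V\setminus V(M)}\det L[V\setminus(V(M)\cup R)]\,.
\]
The inner sum is the sum of all principal minors of $L[V\setminus V(M)]$, which is $\det K[V\setminus V(M)]$.
\end{proof}

Next we write $a_r$ as an average. Let $C$ be a vertex cover, where $C=V$ is allowed. Orient the edges so that every tail lies in $C$. For $\xi\in\{\pm1\}^C$, put $\xi_v=0$ for $v\notin C$. Let $\Delta(\xi)$ be the diagonal matrix with entries
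\[
 \Delta(\xi)_{vv}=z\,\xi_v+z'\sum_{u\to v}w_{uv}\,\xi_u\,,
\]
where $z$ and $z'$ are indeterminates, and define
\[
 p_r(\xi)=[z^rz'^r]\det\bigl(K+\Delta(\xi)\bigr)\,.
\]
This is a homogeneous polynomial of degree $2r$ in $\xi$. Each of its values can be computed in polynomial time, by interpolation in $z$ and $z'$.

\begin{lemma}[Matchings from random signs]\label{lem:average}
The average of $p_r$ over $\{\pm1\}^C$ is $a_r$.
\end{lemma}

\begin{proof}
Expanding the determinant in the entries of $\Delta(\xi)$ gives
\[
 p_r(\xi)=\sum_{R,S}\det K[V\setminus(R\cup S)]\,\prod_{u\in R}\xi_u\,\prod_{v\in S}\Bigl(\sum_{u\to v}w_{uv}\,\xi_u\Bigr)\,,
\]
where $R\subseteq C$ and $S\subseteq V$ are disjoint sets of size $r$. A term of the last product chooses an in-neighbor $\pi(v)$ for each $v\in S$. The monomial $\prod_{u\in R}\xi_u\prod_{v\in S}\xi_{\pi(v)}$ has average $1$ if all its exponents are even, and average $0$ otherwise. In the first case, every vertex of $R$ lies in the image of $\pi$. Since $|R|=|S|$, the exponents are therefore all even if and only if $\pi$ is a bijection from $S$ to $R$. Such a bijection is a matching with tails $R$ and heads $S$. Each $r$-edge matching arises exactly once, because the orientation is fixed.
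\end{proof}

The average needs only a small part of the cube when the degree is low. This is the symmetrization argument that underlies~\cite{Lee16}.

\begin{lemma}[Averaging from few points]\label{lem:few}
Let $p$ be a homogeneous polynomial of degree $2r\le n$ in $n$ variables. Its average over $\{\pm1\}^n$ can be computed in time $O^*\bigl(\binom n{\le r}\bigr)$ from its values at the points with at most $r$ negative entries.
\end{lemma}

\begin{proof}
Let $\bar p(j)$ be the average of $p$ over the points with exactly $j$ negative entries. Substitute $\xi_v=1-2u_v$ with $u_v\in\{0,1\}$, and reduce to a multilinear polynomial in $u$. A monomial of degree $k$ in $u$ has average $\binom jk/\binom nk$ over these points. Hence $\bar p$ is a polynomial in $j$ of degree at most $2r$.

Since $p(-\xi)=p(\xi)$, we have $\bar p(j)=\bar p(n-j)$ for $j=0,\dots,n$. These are more than $2r$ points, so the equation is a polynomial identity. It follows that $\bar p$ is a polynomial of degree at most $r$ in $(n-2j)^2$. The numbers $(n-2j)^2$ for $j=0,\dots,r$ are distinct, so we can interpolate $\bar p$ from $\bar p(0),\dots,\bar p(r)$. The desired average is $2^{-n}\sum_j\binom nj\bar p(j)$.
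\end{proof}

For large matchings, we use the ordering argument of Koivisto~\cite{Koi09}. Let $\varphi=(1+\sqrt5)/2$.

\begin{lemma}[Large matchings]\label{lem:large}
The number $a_r$ can be computed in time $O^*(\varphi^{2(n-r)})$.
\end{lemma}

\begin{proof}
Let $V=\{1,\dots,n\}$ and $\ell=n-2r$. We compute sparse tables $f_0,\dots,f_r$ indexed by vertex sets. Start with $f_0(S)=\det K[S]$ for all sets $S$ of size $\ell$. To obtain $f_{i+1}$, go through all entries $f_i(S)$ and let $u=\min(V\setminus S)$. For every neighbor $v\notin S$ of $u$, add $w_{uv}f_i(S)$ to $f_{i+1}(S\cup\{u,v\})$.

For each initial set $S$, this rule generates every perfect matching of $G[V\setminus S]$ exactly once, with its edges ordered by their smaller ends. Hence $f_r(V)=a_r$.

By induction, every set that occurs in $f_i$ has size $\ell+2i$ and contains $\{1,\dots,i\}$. So the table has at most $\binom{n-i}{\ell+i}$ entries. Since $1+1/\varphi=\varphi$, the binomial theorem gives $\binom Nk\varphi^{-k}\le\varphi^N$ for all $N$ and $k$. The number of entries is thus at most $\varphi^{n+\ell}=\varphi^{2(n-r)}$.
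\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
By Lemma~\ref{lem:mark}, it suffices to compute all $a_r$. For $r\le n/3$, apply Lemmas~\ref{lem:average} and~\ref{lem:few} with $C=V$. By~\eqref{eq:entropy}, this takes time $O^*(2^{H(1/3)n})$, and $2^{H(1/3)}<1.89$. For $r>n/3$, Lemma~\ref{lem:large} takes time $O^*(\varphi^{4n/3})$, and $\varphi^{4/3}<1.8996$. All numbers that occur have polynomial length.

Given a vertex cover $C$ of size $\tau$, we instead compute each average in Lemma~\ref{lem:average} directly, by running through the $2^\tau$ sign vectors.
\end{proof}

\section{The four-state Potts model in time \texorpdfstring{$O^*(1.999997^n)$}{O*(1.999997\^{}n)}}

We give the algorithm for $Z_4$, and derive $Z_3$ from it at the end of the section.

An isolated vertex multiplies $Z_4$ by $4$, so we may assume that $3600$ divides~$n$. Fix a partition $V=U\mathbin{\dot\cup}B$ and parameters
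\[
 b=|B|=n/12\,,\qquad |U|=11b\,,\qquad d=b/150\,,\qquad \gamma=10^{-7}\,.
\]
The integers $b$, $d$, and $|U|$ are even.

We substitute $y=\theta^4$ and compute in the ring $\Q[\theta,\theta^{-1},t]$, where $t$ is an auxiliary indeterminate. All exponents that occur will be $O(n+m)$ in absolute value. All coefficients will have polynomial length, because we only form sums of $2^{O(n)}$ terms with a common denominator of polynomial length, products of boundedly many such sums, and the matrix products of Theorem~\ref{thm:rect}. So each ring operation takes polynomial time.

\subsection{Relaxed colorings}

A \emph{relaxed coloring} $J$ assigns a set $J_v\subseteq\{1,2,3,4\}$ to each vertex $v$, subject to
\[
 |J_v|=1\ \text{ for all }v\in U\,,\qquad\text{and}\qquad\sum_{v\in B}|J_v|=b\,.
\]
Its \emph{weight} and its \emph{odd set} are
\[
 W(J)=\prod_{uv\in E}y^{|J_u\cap J_v|}\,,\qquad
 \operatorname{odd}(J)=\{v\in B:|J_v|\text{ is odd}\}\,.
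\]
For $D\subseteq B$, let $N(D)$ be the total weight of the relaxed colorings with odd set $D$. If the odd set is all of $B$, then the size constraint forces every $J_v$ to be a singleton. Therefore
\[
 Z_4(G;y)=N(B)\,.
\]
For $X\subseteq B$, define the Fourier transform
\[
 P(X)=\sum_{D\subseteq B}(-1)^{|X\cap D|}N(D)\,.
\]
Call $X$ \emph{unbalanced} if $\bigl||X|-b/2\bigr|>d/2$.

Fourier inversion recovers $N(B)$ from all $2^b$ values of $P$. The next lemma trades the balanced values for values of $N$ on small sets.

\begin{lemma}[Removing the balanced terms]\label{lem:band}
There are rational numbers $\alpha_j$ and $\beta_j$, computable in time polynomial in $b$, such that
\begin{equation}\label{eq:band}
 N(B)=\sum_{\substack{X\subseteq B\\X\text{ unbalanced}}}\beta_{|X|}\,P(X)
 \;+\sum_{\substack{D\subseteq B\\|D|\le d}}\alpha_{|D|}\,N(D)\,.
\end{equation}
\end{lemma}

\begin{proof}
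Let $p$ be the polynomial of degree at most $d$ with $p(j)=(-1)^j$ for the $d+1$ integers $j$ that satisfy $|j-b/2|\le d/2$. Put $\beta_j=2^{-b}\bigl((-1)^j-p(j)\bigr)$. By Fourier inversion,
\[
 N(B)=2^{-b}\sum_{X}(-1)^{|X|}P(X)
 =\sum_X\beta_{|X|}P(X)+2^{-b}\sum_Xp(|X|)P(X)\,.
\]
Only unbalanced sets contribute to the first sum on the right. The second term equals $\sum_D\alpha_{|D|}N(D)$, where for $|D|=j$ we set
\[
 \alpha_j=2^{-b}\sum_Xp(|X|)(-1)^{|X\cap D|}
 =2^{-b}\sum_{i,k}(-1)^i\binom ji\binom{b-j}k\,p(i+k)\,.
\]
It remains to see that $\alpha_j=0$ for $j>d$. The function $p(|X|)$ is a linear combination of the functions $[I\subseteq X]$ with $|I|\le d$. For each such $I$, there is a vertex in $D\setminus I$. Toggling its membership in $X$ preserves $[I\subseteq X]$ and negates $(-1)^{|X\cap D|}$, so the terms cancel in pairs.
\end{proof}

\subsection{Evaluating the two kinds of terms}

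For an integer vector $s\in\Z^V$, let
\[
 \Theta(s)=\theta^{\sum_{uv\in E}s_us_v}\,.
\]
We write $\Theta(r,s)$ when the vector is given by its parts $r\in\Z^U$ and $s\in\Z^B$. The next lemma says that a sum over such parts $s$ can be tabulated for all $r$ at almost no cost beyond the size of the table.

\begin{lemma}[Summing out the block]\label{lem:table}
Let $\Omega$ be $\{-1,1\}$ or $\{0,2\}$. Suppose we are given a list of at most $3^b$ vectors $s\in\{-4,\dots,4\}^B$ with coefficients $c_s$. Then the values
\[
 g(r)=\sum_sc_s\,\Theta(r,s)\qquad\text{for all }r\in\Omega^U
\]
can be computed in time $O^*(2^{(1+\gamma)|U|})$.
\end{lemma}

\begin{proof}
Split $U$ into halves $U'$ and $U''$, and write $r=(r',r'')$ accordingly. Let $e(r',s)$ be the sum of $r_us_v$ over the edges $uv$ with $u\in U'$ and $v\in B$. Define $e(r'',s)$ in the same way. Then
\[
 g(r',r'')=\Theta(r,0)\sum_s\Bigl(c_s\,\Theta(0,s)\,\theta^{e(r',s)}\Bigr)\cdot\theta^{e(r'',s)}\,.
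\]
The sum is the entry $(r',r'')$ of a matrix product with outer dimensions $2^{|U|/2}=2^{5.5b}$ and inner dimension at most $3^b$. Since $\log_23<1.585<0.29\cdot5.5$, Theorem~\ref{thm:rect} applies.
\end{proof}

We evaluate the terms $P(X)$ one color class at a time.

\begin{lemma}[Terms of the first kind]\label{lem:first}
For each $X\subseteq B$, the value $P(X)$ can be computed in time $O^*(2^{(1+\gamma)|U|})$.
\end{lemma}

\begin{proof}
Describe a relaxed coloring by its color classes $S_l=\{v:l\in J_v\}$ for $l=1,\dots,4$. The sets $S_l\cap U$ partition $U$, and the sets $S_l\cap B$ are arbitrary subject to having total size $b$. Since $y=\theta^4$, we have
\[
 W(J)=\prod_{l=1}^4\Theta(2\cdot\one_{S_l})\,,\qquad
 (-1)^{|X\cap\operatorname{odd}(J)|}=\prod_{l=1}^4(-1)^{|X\cap S_l|}\,.
\]
For $R\subseteq U$, put
\[
 g(R)=\sum_{S\subseteq B}t^{|S|}(-1)^{|X\cap S|}\,\Theta(2\cdot\one_R,\,2\cdot\one_S)\,.
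\]
Then
\[
 P(X)=[t^b]\sum_{U_1\dot\cup U_2\dot\cup U_3\dot\cup U_4=U}\ \prod_{l=1}^4g(U_l)\,.
\]
We tabulate $g$ by Lemma~\ref{lem:table} and evaluate the first sum in~\eqref{eq:convolutions}.
\end{proof}

For the terms $N(D)$, we factor the weight differently. Represent the four colors by the rows of a Hadamard matrix,
\[
 \eta_1=(1,1,1,1),\quad
 \eta_2=(1,1,-1,-1),\quad
 \eta_3=(1,-1,1,-1),\quad
 \eta_4=(1,-1,-1,1)\,.
\]
Represent a set $I$ of colors by $h(I)=\sum_{l\in I}\eta_l$, and name its coordinates $h_0(I),\dots,h_3(I)$. The rows are orthogonal and have squared length $4$, so $\langle h(I),h(I')\rangle=4|I\cap I'|$. Consequently,
\begin{equation}\label{eq:hadamard}
 W(J)=\prod_{i=0}^3\Theta\Bigl(\bigl(h_i(J_v)\bigr)_{v\in V}\Bigr)\,.
\end{equation}
We always have $h_0(I)=|I|$. The triple $(h_1(I),h_2(I),h_3(I))$ behaves as follows.
\begin{enumerate}
\item[(a)] The four singletons correspond bijectively to the four vectors in $\{\pm1\}^3$ whose entries have product $1$.
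\item[(b)] The six pairs correspond bijectively to the six vectors $(\pm2,0,0)$, $(0,\pm2,0)$, and $(0,0,\pm2)$.
\item[(c)] The empty set and the full set both give $(0,0,0)$.
\end{enumerate}
Property (b) is where the number four matters. A vertex with two colors appears in only one of the last three factors of~\eqref{eq:hadamard}.

\begin{lemma}[Terms of the second kind]\label{lem:second}
For each $D\subseteq B$, the value $N(D)$ can be computed in time
\[
 O^*\bigl(8^{|D|}\cdot2^{H(1/3)b}\cdot2^{(1+\gamma)|U|}\bigr)\,.
\]
\end{lemma}

\begin{proof}
There are eight sets of colors of odd size. We enumerate the $8^{|D|}$ choices of the sets $J_v$ for $v\in D$, and we fix one of them from now on. For $i=0,\dots,3$, let $o_i\in\Z^B$ have the entries $h_i(J_v)$ on $D$ and zeros elsewhere. Put $B'=B\setminus D$. We regard vectors on $B'$ as vectors on $B$ that vanish on $D$.

\smallskip\noindent\emph{Encoding the remaining choices.}
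By (a), (b), and (c), the extensions of our choice to a relaxed coloring with odd set $D$ correspond bijectively to the following data:
\begin{itemize}
\item vectors $r_1,r_2,r_3\in\{\pm1\}^U$ with $r_1r_2r_3=\one_U$;
\item vectors $s_1,s_2,s_3\in\{0,\pm2\}^{B'}$ with pairwise disjoint supports $C_1,C_2,C_3$, whose union $C$ is the set of vertices with two colors;
\item a set $Q\subseteq B'\setminus C$ of vertices with four colors, such that
\begin{equation}\label{eq:budget}
 \sum_{v\in D}|J_v|+2|C|+4|Q|=b\,.
\end{equation}
\end{itemize}
By~\eqref{eq:hadamard}, the weight of the extension is
\[
 \Theta(\one_U,\,o_0+2\cdot\one_C+4\cdot\one_Q)\,\prod_{i=1}^3\Theta(r_i,\,o_i+s_i)\,.
\]
For $C\subseteq B'$, let $\Lambda(C)$ be the sum of the first factor over all $Q\subseteq B'\setminus C$ that satisfy~\eqref{eq:budget}. We tabulate $\Lambda$ in time $O^*(3^b)$.

We also enumerate the sizes $c_i=|C_i|$, for which there are polynomially many choices. By~\eqref{eq:budget}, we need only consider $c_1+c_2+c_3\le b/2$. For fixed sizes, we must compute
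\begin{equation}\label{eq:goal}
 \sum_{r_1r_2r_3=\one_U}\ \sum_{s_1,s_2,s_3}
 [C_1,C_2,C_3\text{ pairwise disjoint}]\;\Lambda(C_1\cup C_2\cup C_3)\,
 \prod_{i=1}^3\Theta(r_i,\,o_i+s_i)\,,
\end{equation}
where $s_i$ ranges over the vectors in $\{0,\pm2\}^{B'}$ whose support $C_i$ has size $c_i$. The three indices play the same role in this expression, so we may assume that $c_3$ is largest. Then
\[
 c:=c_1+c_2\le b/3\,.
\]

\smallskip\noindent\emph{Separating the three supports.}
Let $S\subseteq B'$ have size $c$. Inclusion--exclusion gives
\[
 [C_1\cup C_2=S]=\sum_{Y\subseteq S}(-1)^{|S\setminus Y|}\,[C_1\subseteq Y]\,[C_2\subseteq Y]\,.
\]
Moreover, $C_1\cup C_2=S$ forces $C_1$ and $C_2$ to be disjoint, because $|S|=c_1+c_2$. Multiply by $\Lambda(S\cup C_3)$ and sum over all sets $S\subseteq B'\setminus C_3$ of size $c$. This yields
\begin{equation}\label{eq:separate}
 [C_1,C_2,C_3\text{ pairwise disjoint}]\;\Lambda(C_1\cup C_2\cup C_3)
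 =\sum_{\substack{Y\subseteq B'\\|Y|\le c}}[C_1\subseteq Y]\,[C_2\subseteq Y]\,\mu_Y(C_3)\,,
\end{equation}
where
\[
 \mu_Y(C_3)=\sum_{\substack{Y\subseteq S\subseteq B'\setminus C_3\\|S|=c}}(-1)^{|S\setminus Y|}\,\Lambda(S\cup C_3)\,.
\]
For each $Y$, define three functions on $\{\pm1\}^U$ by
\begin{align*}
 g_i^Y(r)&=\sum_{|\supp s|=c_i}[\supp s\subseteq Y]\;\Theta(r,\,o_i+s)\qquad(i=1,2)\,,\\
 g_3^Y(r)&=\sum_{|\supp s|=c_3}\mu_Y(\supp s)\;\Theta(r,\,o_3+s)\,,
\end{align*}
where $s$ ranges over $\{0,\pm2\}^{B'}$. Substituting~\eqref{eq:separate} into~\eqref{eq:goal} turns it into
\[
 \sum_{\substack{Y\subseteq B'\\|Y|\le c}}\ \ \sum_{r_1r_2r_3=\one_U}g_1^Y(r_1)\,g_2^Y(r_2)\,g_3^Y(r_3)\,.
\]

\smallskip\noindent\emph{Running time.}
By~\eqref{eq:entropy}, there are at most $2^{H(1/3)b}$ sets $Y$. For each of them, we tabulate $\mu_Y$ by going through the at most $3^b\le2^{|U|}$ disjoint pairs $(S,C_3)$. Each $g_i^Y$ is a sum over at most $3^b$ vectors, so Lemma~\ref{lem:table} tabulates it in time $O^*(2^{(1+\gamma)|U|})$. Finally, the inner sum is the second sum in~\eqref{eq:convolutions}.
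\end{proof}

It remains to add up the costs.

\begin{proof}[Proof of Theorem~\ref{thm:potts}]
We compute $Z_4(G;\theta^4)=N(B)$ by~\eqref{eq:band}.

We have $d^2/(2b)=b/45000=n/540000$. By~\eqref{eq:hoeffding} and Lemma~\ref{lem:first}, the first sum in~\eqref{eq:band} takes time
\[
 O^*\bigl(2^{(1+\gamma)|U|}\cdot2^b\,e^{-n/540000}\bigr)
 \le O^*\Bigl(\bigl(2^{1+\gamma}e^{-1/540000}\bigr)^n\Bigr)\,,
\]
and $2^{1+\gamma}e^{-1/540000}<1.9999965$.

By~\eqref{eq:entropy} and Lemma~\ref{lem:second}, the second sum takes time $O^*(2^{(1+\gamma)|U|+\kappa b})$, where
\[
 \kappa=H(1/150)+\frac3{150}+H(1/3)<0.0578+0.02+0.9183<0.997\,.
\]
This is at most $O^*(2^{(1+\gamma-0.00025)n})$, which is smaller than the first bound. The coefficient of $y^j$ in $Z_4(G;y)$ is the coefficient of $\theta^{4j}$ in the result.

To obtain $Z_3$, form $G'$ by adding a new vertex and joining it to every vertex of $G$ by $m+1$ parallel edges. A coloring of $G'$ has at most $m$ monochromatic edges if and only if the color of the new vertex is not used on $G$. Hence, for every $q\ge2$ and $0\le j\le m$,
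\begin{equation}\label{eq:apex}
 [y^j]\,Z_q(G';y)=q\cdot[y^j]\,Z_{q-1}(G;y)\,.
\end{equation}
The graph $G'$ has $n+1$ vertices and polynomially many edges, so the case $q=4$ of~\eqref{eq:apex} completes the proof.
\end{proof}

Corollary~\ref{cor:tutte} follows from standard identities, which we recall in the appendix.

\appendix
\section{Consequences for the Tutte plane}

\begin{proof}[Proof of Corollary~\ref{cor:tutte}]
Let $f_j$ be the number of forests of $G$ with $j$ edges. Each of them has $n-j$ components, so~\eqref{eq:tutte} gives
\[
 T(G;x,1)=\sum_{j=0}^{n-k(E)}f_j\,(x-1)^{n-j-k(E)}\,.
\]
Theorem~\ref{thm:forests} therefore covers the line $y=1$.

Now let $q=(x-1)(y-1)\in\{1,2,3,4\}$. Write the weight of an edge $uv$ as $1+(y-1)[\sigma(u)=\sigma(v)]$ and expand the product over all edges. This gives
\[
 Z_q(G;y)=\sum_{A\subseteq E}q^{k(A)}(y-1)^{|A|}=(x-1)^{k(E)}(y-1)^n\,T(G;x,y)\,,
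\]
and the factor in front of $T$ is nonzero. Theorem~\ref{thm:potts} computes $Z_3$ and $Z_4$. One further application of~\eqref{eq:apex} gives $Z_2$, and $Z_1(G;y)=y^m$.

The number of nowhere-zero $\Z_q$-flows of $G$ is $|T(G;0,1-q)|$, and the point $(0,1-q)$ lies on the hyperbola $(x-1)(y-1)=q$. Finally, if $j$ is the smallest exponent with a nonzero coefficient in $Z_q(G;y)$, then a maximum $q$-cut has $m-j$ edges, and that coefficient counts the colorings that attain it.
\end{proof}

\end{document}
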